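\documentclass{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\d}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\epsilon}
\newcommand{\Sff}{\mathcal{S}}
\newcommand{\Pff}{\mathcal{P}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\OB}{OB}

\title[Exact fillings with arbitrary fundamental group]{Exact fillings of one contact 3-manifold with arbitrary fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(Y,\xi)$ be a closed contact 3-manifold. The fundamental group of a Stein filling of $(Y,\xi)$ is a quotient of $\pi_1(Y)$, so the first Betti numbers of its Stein fillings are bounded, and their third Betti numbers vanish. We show that there are no such bounds for exact fillings. We give contact 3-manifolds, among them Brieskorn homology spheres with their canonical contact structures, each of which has, for every finitely presented group $G$, an exact filling with fundamental group $G$.
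\end{abstract}

\maketitle

\section{Introduction}

Let $(Y,\xi)$ be a closed, connected contact 3-manifold. A Stein filling $W$ of $(Y,\xi)$ is built from handles of index at most $2$. Hence $\pi_1(Y)$ surjects onto $\pi_1(W)$, and we have $b_1(W)\leq b_1(Y)$ and $b_3(W)=0$. The second Betti number can be unbounded, by a theorem of Baykur and Van Horn-Morris \cite{BV1}. Every finitely presented group is the fundamental group of a Stein filling (see \cite{AO}), but the contact manifold is forced to vary with the group.

An exact filling of $(Y,\xi)$, that is, a connected Liouville domain with contact boundary $(Y,\xi)$, may need 3-handles \cite{McD,Bow}. Still, exact fillings deform to Stein fillings when $(Y,\xi)$ is planar \cite{Wen}, and their Betti numbers are bounded when $(Y,\xi)$ has a Calabi-Yau cap \cite{LMY}. This leaves the question whether $b_1$ and $b_3$ are bounded on the exact fillings of every contact 3-manifold, as they are on its Stein fillings. As far as we know, this question has been open. We show that the answer is negative, and that in general there is no restriction on the fundamental group at all.

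Let $\Sigma_g$ be the compact oriented surface of genus $g$ with one boundary component, and let $t_\d$ be the right-handed Dehn twist about its boundary. For a compact oriented surface $S$ with boundary, $\Mod(S)$ denotes the mapping class group relative to $\d S$, and $\Pff(S)\subset \Mod(S)$ is the monoid generated by right-handed twists about nonseparating curves. We write $\OB(S,\phi)$ for the contact manifold supported by the open book with page $S$ and monodromy $\phi$.

\begin{theorem}\label{main}
For every sufficiently large $g$ there is an integer $k$ with the following property. Let $\phi\in\Pff(\Sigma_g)$ and $(Y,\xi)=\OB(\Sigma_g,t_\d^k\phi)$. Then for every finitely presented group $G$ there is an exact filling $W$ of $(Y,\xi)$ such that $\pi_1(W)\cong G$ and the map $\pi_1(Y)\to\pi_1(W)$ is trivial.

In particular, this holds for the canonical contact structure on the Brieskorn manifold $\Sigma(2,2g+1,n)$ whenever $n\geq (4g+2)k$.
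\end{theorem}

The Brieskorn manifolds in the statement are integral homology spheres when $n$ is prime to $4g+2$.

If exactness is dropped, it is easy to make $b_1$ unbounded. One closes up one boundary component of McDuff's domain \cite{McD} with Eliashberg's cap \cite{Eli} and takes fiber sums inside the cap. The resulting fillings contain closed symplectic surfaces, so they are not exact. We use instead many copies of the Liouville domain with disconnected boundary found by Geiges \cite{Gei} and Mitsumatsu \cite{Mit}, one for each generator of $G$. Bowden \cite{Bow} previously used such a domain to find exactly fillable contact manifolds without Stein fillings. Relations are imposed along tori, as in Gompf's theorem on closed symplectic 4-manifolds \cite{Gom} and in \cite{AO}. The point is to do this with exact tori, and without increasing the genus of an open book on the boundary.

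In Sec.~(\ref{domain}) we associate to $G$ a Liouville domain whose boundary has an open book with a page independent of $G$. In Sec.~(\ref{boundary}) we make the monodromy independent of $G$ as well. For this we adapt the construction of arbitrarily long positive factorizations in \cite{BV2,DKP,BMV}.

\section{A Liouville domain for each finitely presented group}\label{domain}

A \emph{Liouville hypersurface} in a contact 3-manifold with contact form $\alpha$ is a compact surface $F$ for which $(F,\alpha|_F)$ is a Liouville domain. If $\alpha$ is a Giroux form for an open book, then removing a thin collar from the closure of a page leaves a Liouville hypersurface, which we also call a page. The inclusion of a page is surjective on fundamental groups.

We begin with the piece that accounts for one generator. The annuli in it are the Lagrangian cylinders over closed orbits of an Anosov flow studied in \cite{CLMM}.

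\begin{lemma}\label{block}
There are a connected two-dimensional Liouville domain $(F,\beta)$ with disjoint, oriented, simple closed curves $\gamma_1,\gamma_2,\gamma_3\subset F$, and a Liouville domain $(V,\lambda)$, diffeomorphic to $[-1,1]\times M$ for a closed connected 3-manifold $M$, with the following properties.
\begin{enumerate}
\item For each of the two components $Y_\pm$ of $\d V$ there is an embedding $i_\pm: F\to Y_\pm$ onto a page of a supporting open book, with $i_\pm^*\lambda=\beta$.
\item There are disjoint annuli $L_1,L_2,L_3\subset V$ on which $\lambda$ vanishes, with $\d L_j=i_-(\gamma_j)\cup i_+(\gamma_j)$. The oriented curves $i_-(\gamma_j)$ and $i_+(\gamma_j)$ are homotopic in $L_j$.
\item For each $j$ there is a properly embedded arc $a_j\subset F$ which meets $\gamma_1\cup\gamma_2\cup\gamma_3$ transversely in a single point, and this point lies on $\gamma_j$.
\end{enumerate}
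\end{lemma}

\begin{proof}
Let $u=(1+\sqrt5)/2$, and let $a\mapsto a'$ be the Galois conjugation of $\Z[u]$, so that $u'=-1/u$. The lattice $\Gamma=\{(a',a):a\in\Z[u]\}\subset\R^2$ is preserved by $B(x,y)=(-x/u,uy)$. On $[-1,1]_s\times(\R^2/\Gamma)\times\R_z$ consider
$$\lambda=se^z\,dx+e^{-z}\,dy,\qquad \tau\big(s,(x,y),z\big)=\big(-s,B(x,y),z+\log u\big).$$
The form $d\lambda$ is symplectic, and the Liouville vector field $2s\,\d_s-\d_z$ points outward along $s=\pm1$. Moreover $\tau^*\lambda=\lambda$. The quotient by $\tau^2$ is therefore a Liouville domain $V=[-1,1]\times M$, where $M$ is the mapping torus of $B^2$. The map $\tau$ descends to an involution of $V$ which preserves $\lambda$ and exchanges $Y_+=\{s=1\}$ with $Y_-=\{s=-1\}$.

The number of fixed points of $B^n$ on $\R^2/\Gamma$ is $|(u^n-1)(u'^{\,n}-1)|$, which tends to infinity. So we can choose points $o_1,o_2,o_3$ of odd period on three different orbits of $B$. Let $L_j$ be the image of $[-1,1]\times\{o_j\}\times\R$ in $V$. These are disjoint annuli on which $\lambda$ vanishes, and the Liouville vector field is tangent to them. Since the period of $o_j$ is odd, $Bo_j$ lies on the $B^2$-orbit of $o_j$, and hence $\tau(L_j)=L_j$. Orient both boundary curves of $L_j$ by $\d_z$. They are then homotopic in $L_j$, and $\tau$ exchanges them preserving their orientations.

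The curves $K_j=L_j\cap Y_+$ form a Legendrian link. Choose a contact cell decomposition of $Y_+$ whose 1-skeleton contains this link. By \cite{Gir} (see also \cite{Etn}), the ribbon $F$ of the 1-skeleton is a page of a supporting open book. Let $\alpha$ be a Giroux form for it. After multiplying $\alpha$ by a large constant, we enlarge $V$ inside its completion so that $\lambda$ restricts to $\alpha$ on $Y_+$. We enlarge the other end by the $\tau$-image of the same collar, and we extend the annuli by the Liouville flow.

Now put $\beta=\alpha|_F$ and $\gamma_j=K_j$, let $i_+$ be the inclusion, and let $i_-=\tau\circ i_+$. For $a_j$ take the cocore of the band of the ribbon along any edge of $K_j$.
\end{proof}

We fix these data for the rest of the paper. Note that $\beta$ vanishes on each $\gamma_j$. The three annuli will let us use each generator in three relators, and the next lemma shows that this is enough. It is a variation on the fact that every graph has a subdivision which embeds in a book with three pages \cite{BK}.

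Two disjoint subsets of $\{1,\dots,N\}$ \emph{cross} if there are $a<b<c<d$ with $a,c$ in one of them and $b,d$ in the other. A \emph{noncrossing family} is a collection of nonempty, pairwise disjoint subsets, no two of which cross. For $S=\{i_1<\dots<i_m\}$ we write $x_S=x_{i_1}\cdots x_{i_m}$.

\begin{lemma}\label{presentation}
Every finitely presented group $G$ has a presentation
$$G=\langle\, x_1,\dots,x_N \mid x_S,\ S\in\Sff_1\cup\Sff_2\cup\Sff_3\,\rangle$$
in which $\Sff_1$, $\Sff_2$ and $\Sff_3$ are noncrossing families.
\end{lemma}

\begin{proof}
Start from a finite presentation with at least one generator. For each generator $y$ add a generator $\bar y$ and the relator $y\bar y$. We may then assume that the relators $r_1,\dots,r_m$ are nonempty positive words and that every generator occurs in one of them. Let $y^0=(y^0_1,\dots,y^0_\ell)$ be the sequence of letters of $r_1r_2\cdots r_m$.

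We pass from a sequence $y^t$ to a sequence $y^{t+1}$ by reversing its order. When $t$ is even, we may in addition exchange two neighboring entries. Two such steps can effect any adjacent transposition. Hence, for some even $R\geq2$, we can reach a sequence $y^R$ in which the occurrences of each letter are consecutive. Let $\pi_t$ be the permutation used in step $t$, so that $y^{t+1}_{\pi_t(i)}=y^t_i$.

Take generators $x_{t,i}$ for $0\leq t\leq R$ and $1\leq i\leq\ell$, ordered lexicographically. We refer to those with a given $t$ as row $t$. Whenever $y^R_i=y^R_{i+1}$, insert one more generator $w_i$ between $x_{R,i}$ and $x_{R,i+1}$. The relators are
\begin{itemize}
\item[(a)] for each $r_l$, the increasing product of the $x_{0,i}$ over the positions of $r_l$,
\item[(b)] $x_{t,i}\,x_{t+1,\pi_t(i)}$ for $0\leq t<R$ and $1\leq i\leq \ell$,
\item[(c)] $x_{R,i}\,w_i$ for each $w_i$,
\item[(d)] $w_i\,x_{R,i+1}$ for each $w_i$.
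\end{itemize}
Relators (b) eliminate all rows but the last. Relators (c) and (d) eliminate the $w_i$ and leave one generator for each letter. Since $R$ is even, $x_{0,i}$ becomes $y^0_i$, and relators (a) become $r_1,\dots,r_m$. So this is a presentation of $G$.

For a fixed $t$, the pairs in (b) lie in rows $t$ and $t+1$. They are nested, except that two of them cross if an exchange was made in step $t$. In that case call one of these two pairs exceptional. Let $\Sff_1$ consist of the sets in (a) and the pairs in (b) with $t$ odd. Let $\Sff_2$ consist of the nonexceptional pairs in (b) with $t$ even and the pairs in (c). Let $\Sff_3$ consist of the exceptional pairs and the pairs in (d).

Within each family, sets coming from different steps or of different types lie in different rows, and the sets in (a), (c) and (d) are intervals. Hence the three families are noncrossing.
\end{proof}

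The pieces will be joined by Avdek's Liouville connect sum \cite{Avd}. For pages of open books in dimension three, such cobordisms were also constructed in \cite{BEV,Bal}.

\begin{theorem}[Avdek]\label{sum}
Let $X$ be a possibly disconnected four-dimensional Liouville domain, and let $F_-$ and $F_+$ be disjoint Liouville hypersurfaces in $\d X$, both identified with $(F,\beta)$. For small $\ep>0$, the handle
$$H=F\times[-1,1]_\theta\times[-\ep,\ep]_v,\qquad \lambda_H=\beta-\theta\,dv-2v\,d\theta,$$
can be attached to $X$ along $\theta=\pm1$, with $F\times\{\pm1\}\times\{0\}$ glued to $F_\pm$, so that the result is a Liouville domain after smoothing.

Suppose that $F_-$ and $F_+$ are pages of open books on two different components of $\d X$. Then the new boundary component is supported by an open book with page $F$, whose monodromy is the composition of the two monodromies. The old pages away from the attaching region are pages of this open book.
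\end{theorem}

\begin{proposition}\label{key}
For every finitely presented group $G$ there are a mapping class $\psi\in\Mod(F)$ and an exact filling $Z$ of $\OB(F,\psi)$ such that the quotient of $\pi_1(Z)$ by the normal closure of the image of $\pi_1(\d Z)$ is isomorphic to $G$.
\end{proposition}

\begin{proof}
Present $G$ as in Lem.~(\ref{presentation}). Let $D$ be the unit disk with its radial Liouville form $\lambda_D$, and give $F\times D$ the form $\beta+\lambda_D$. We add a collar to $F$ and round the corners inside this collar. The boundary of the resulting domain is $\OB(F,\mathrm{id})$, and $F\times\{p\}$ is a page for each $p\in\d D$.

Choose points $p_1^-,p_1^+,\dots,p_N^-,p_N^+$ on $\d D$, in this cyclic order, and take copies $V_1,\dots,V_N$ of $V$. Attach a handle $H_i^\pm$ as in Thm.~(\ref{sum}) between $F\times\{p_i^\pm\}$ and the page $i_\pm(F)$ of $\d V_i$. Each of these $2N$ handles joins two different boundary components. We obtain a connected Liouville domain $(Z_0,\lambda)$ with boundary $\OB(F,\psi)$ for some $\psi$. If $p\in\d D$ is away from the points $p_i^\pm$, then $F\times\{p\}$ is a page of this open book.

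Collapse $F\times D$ and each $V_i$ to a vertex, and each handle to an edge. The fundamental group of the resulting graph is free on $x_1,\dots,x_N$, where $x_i$ runs out through $H_i^-$ and back through $H_i^+$. By van Kampen's theorem, the induced surjection
$$\rho:\pi_1(Z_0)\to\langle x_1,\dots,x_N\rangle$$
has kernel normally generated by the images of $\pi_1(F\times D)$ and of the $\pi_1(V_i)$. The group $\pi_1(V_i)$ is generated by its page $i_+(F)$, which is homotopic in $Z_0$ to $F\times\{p\}$. Since $F\times\{p\}$ also generates $\pi_1(\d Z_0)$, we conclude that
\begin{equation}\label{kernel}
\ker\rho\ \text{ is the normal closure of the image of }\ \pi_1(\d Z_0).
\end{equation}

Next we construct an exact Lagrangian torus for each relator. Fix $j\in\{1,2,3\}$. For each $S=\{i_1<\dots<i_m\}\in\Sff_j$, join $p^+_{i_l}$ to $p^-_{i_{l+1}}$ by an arc in $D$, for all $l$ modulo $m$. Since $\Sff_j$ is a noncrossing family, the convex hulls of the sets $\{p_i^\pm:i\in S\}$ are disjoint. So all the arcs belonging to $\Sff_j$ can be taken embedded and pairwise disjoint.

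We can also arrange that each arc $\delta$ is radial near its ends and satisfies $\int_\delta\lambda_D=0$. To see this, first take the arcs radial outside the disk of radius $\eta$ and straight inside it, and smooth their corners. The integrals are then $O(\eta^2)$. Choose disjoint thin sectors around the radii through the points $p_i^\pm$. Pushing an arc sideways in one of its two sectors, between the radii $1/2$ and $3/4$, changes its integral by any prescribed amount in an interval around $0$ which does not depend on $\eta$. For small $\eta$, this makes all the integrals zero.

For $S\in\Sff_j$, let $T_S$ be the union of the following Lagrangian annuli:
\begin{itemize}
\item $\gamma_j\times\delta\subset F\times D$, for the arcs $\delta$ belonging to $S$,
\item $\gamma_j\times[-1,1]\times\{0\}\subset H_i^\pm$, for $i\in S$,
\item $L_j\subset V_i$, for $i\in S$.
\end{itemize}
Near its boundary, each annulus lies in the kernel of the Liouville form and so is tangent to the Liouville vector field. The annuli therefore fit together to form a smooth closed Lagrangian surface. By Lem.~(\ref{block})(2) they are glued compatibly with the orientation of $\gamma_j$, so $T_S$ is a torus.

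A basis of $H_1(T_S)$ is given by $\gamma_j$ and a simple closed curve $c_S$ which crosses each annulus once. With a suitable orientation of $c_S$, the element $\rho(c_S)$ is conjugate to $x_S$. On $T_S$ the form $\lambda$ vanishes except along the annuli $\gamma_j\times\delta$, where it equals $\lambda_D|_\delta$. Both of its periods are thus zero, and $T_S$ is exact.

The tori are pairwise disjoint. Indeed, tori from different families lie over different curves $\gamma_j$ and use different annuli $L_j$. Tori from the same family pass through different $V_i$ and $H_i^\pm$, and they lie over disjoint arcs in $D$. Let $T$ be the union of all the tori.

For $i\in S\in\Sff_j$, the properly embedded disk $a_j\times\{0\}\times[-\ep,\ep]\subset H_i^-$ meets $T$ transversely in one point, and this point lies on $T_S$. Hence
\begin{equation}\label{meridian}
\text{the meridian $\mu_S$ of $T_S$ is freely homotopic in $Z_0\setminus T$ to a loop in $\d Z_0$.}
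\end{equation}

Finally, we perform Luttinger surgery \cite{Lut,EP} on each $T_S$. We spell it out to show that exactness is preserved. Identify a neighborhood of $T_S$ symplectically with
$$U=\{(\mathbf q,\mathbf p)\in\R^2/\Z^2\times\R^2:|\mathbf p|<r\}\subset T^*T^2,$$
in such a way that $c_S$ is the $q_1$-circle in the zero section. Since $T_S$ is exact, $\lambda-\mathbf p\cdot d\mathbf q$ is exact on $U$. Subtracting from $\lambda$ the differential of a function supported in $U$, and then decreasing $r$, we may assume that $\lambda=\mathbf p\cdot d\mathbf q$ on $U$.

Let $h(\mathbf p)=p_1\arg(\mathbf p)/2\pi$, a multivalued function on $\R^2\setminus\{0\}$. Its gradient changes by $(1,0)$ as $\mathbf p$ goes once around the origin. So
$$\Phi(\mathbf q,\mathbf p)=(\mathbf q+\nabla h(\mathbf p),\mathbf p)$$
is a well-defined diffeomorphism of $U\setminus T_S$. Since $\nabla h$ is invariant under positive rescaling of $\mathbf p$, we have $\mathbf p\cdot d(\nabla h)=0$, and hence $\Phi^*\lambda=\lambda$. We remove $T_S$ and glue in a new copy of $U$ by $\Phi$.

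Doing this for every $S$ gives a Liouville domain $Z$ which coincides with $Z_0$ near the boundary. The meridian disk of the new copy of $U$ is attached along $\mu_Sc_S'$, where $c_S'$ is a parallel copy of $c_S$. Thus $\pi_1(Z)$ is the quotient of $\pi_1(Z_0\setminus T)$ by the relators $\mu_Sc_S'$.

Now kill the image of $\pi_1(\d Z)$. By (\ref{meridian}) this kills every $\mu_S$, and the quotient of $\pi_1(Z_0\setminus T)$ by the meridians is $\pi_1(Z_0)$. We are left with the quotient of $\pi_1(Z_0)$ by the image of $\pi_1(\d Z_0)$ and the loops $c_S$. By (\ref{kernel}) this group is $\langle x_1,\dots,x_N\mid x_S\rangle=G$.
\end{proof}

\section{The boundary can be made independent of the group}\label{boundary}

The monodromy $\psi$ in Prop.~(\ref{key}) depends on $G$. In this section we absorb it into a fixed mapping class of a larger surface, by attaching Weinstein handles to $Z$. What we need about mapping class groups is the following.

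\begin{lemma}\label{divide}
For every sufficiently large $g$, the surface $\Sigma_g$ can be obtained from $F$ by attaching 1-handles, in such a way that the following holds for some integer $k$. For every $\psi\in\Mod(F)$, extended by the identity, $\psi^{-1}t_\d^k$ is a product of right-handed twists about nonseparating curves which normally generate $\pi_1(\Sigma_g)$.
\end{lemma}

The content of the lemma is that $k$ does not depend on $\psi$. We postpone its proof to the end of the section.

\begin{proof}[Proof of Thm.~(\ref{main})]
Let $g$ and $k$ be as in Lem.~(\ref{divide}), and let $Z$ and $\psi$ be given by Prop.~(\ref{key}). Adding a 1-handle to the page of an open book, and extending the monodromy by the identity, is realized by attaching a Weinstein 1-handle to a filling. This turns $Z$ into an exact filling $Z'$ of $\OB(\Sigma_g,\psi)$. The groups $\pi_1(Z')$ and $\pi_1(\d Z')$ acquire the same new free generators. So the quotient of $\pi_1(Z')$ by the normal closure of the image of $\pi_1(\d Z')$ is still $G$.

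By Lem.~(\ref{divide}),
$$t_\d^k\phi=\psi\,t_{b_1}\cdots t_{b_m}$$
for nonseparating curves $b_1,\dots,b_m$ which normally generate $\pi_1(\Sigma_g)$. Realize these curves as Legendrian knots on successive pages and attach Weinstein 2-handles along them. Each handle composes the monodromy with the corresponding right-handed twist (see \cite{Etn}). We get an exact filling $W$ of $\OB(\Sigma_g,t_\d^k\phi)$.

The 2-handles kill precisely the normal closure of the image of $\pi_1(\Sigma_g)$, which is the normal closure of the image of $\pi_1(\d Z')$. Hence $\pi_1(W)\cong G$. A page of $\d W$ is homotopic in $W$ to a page of $\d Z'$, so $\pi_1(\d W)\to\pi_1(W)$ is trivial.

For the last statement, let $t_1,\dots,t_{2g}$ be the twists about a maximal chain of curves in $\Sigma_g$. The function $z$ on the link of $x^2+y^{2g+1}+z^n=0$ defines an open book with page $\Sigma_g$ and monodromy $(t_1\cdots t_{2g})^n$. It supports the canonical contact structure \cite{CNP}. Since $(t_1\cdots t_{2g})^{4g+2}=t_\d$, this monodromy has the required form when $n\geq(4g+2)k$.
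\end{proof}

\begin{corollary}\label{betti}
Let $(Y,\xi)$ be as in Thm.~(\ref{main}), and let $m\geq1$.
\begin{enumerate}
\item There is an exact filling of $(Y,\xi)$ with $b_1=b_3=m$.
\item There is an exact filling of $(Y,\xi)$ with finite fundamental group, every handle decomposition of which has at least $m$ handles of index $3$.
\item There is a simply connected Liouville domain whose boundary consists of $m$ copies of $(Y,\xi)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $W$ be the filling given by Thm.~(\ref{main}). Since $Y$ is connected and $\pi_1(Y)\to\pi_1(W)$ is trivial, we have $H_3(W)\cong H^1(W,Y)\cong H^1(W)$. Taking $G=\Z^m$ proves (1). Turning a handle decomposition upside down shows that $\pi_1(W)$ is generated by the image of $\pi_1(Y)$ and at most one further element for each 3-handle. Taking $G=(\Z/2)^m$ proves (2). For (3), take $G=\Z/m$ and pass to the universal cover.
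\end{proof}

\begin{remark}
By (\ref{positive}) below, Thm.~(\ref{main}) applies to $\OB(\Sigma_g,\chi t_\d^l)$ for any $\chi\in\Mod(\Sigma_g)$, once $l$ is large. Every closed connected contact 3-manifold has a supporting open book with connected binding and arbitrarily large genus. It follows that each of them can be turned into a manifold as in the theorem by Legendrian surgeries. We have not determined the smallest possible genus. It is positive by \cite{Wen}.
\end{remark}

\begin{proof}[Proof of Lem.~(\ref{divide})]
The facts we use about chain relations, generators and changes of coordinates can be found in \cite{FM}. Let $S$ be a surface of genus $h\geq2$ with connected boundary $\delta$. The monoid $\Pff(S)$ is invariant under conjugation, and
\begin{equation}\label{positive}
\text{for every $\chi\in\Mod(S)$ we have $\chi\,t_\delta^l\in\Pff(S)$ for all large $l$.}
\end{equation}
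Indeed, the chain relation shows that $t_c^{-1}t_\delta\in\Pff(S)$ for one nonseparating curve $c$. Since $t_\delta$ is central, conjugation gives the same for every nonseparating $c$. The twists about these curves generate $\Mod(S)$, and (\ref{positive}) follows.

Attach 1-handles to $F$ to obtain such a surface $S$, and let $g\geq h+3$. Put $n=2h+6$, so that $n\leq 2g$. Let $c_1,\dots,c_{2g}$ be a chain of curves whose union is a spine of $\Sigma_g$, and write $t_i=t_{c_i}$ and $\Pff=\Pff(\Sigma_g)$. Identify $S$ with a regular neighborhood of $c_5\cup\dots\cup c_{n-2}$. Then $\Sigma_g$ is obtained from $S$, and hence from $F$, by attaching 1-handles. Let $d$ and $e$ be the two boundary curves of a regular neighborhood of $c_1\cup\dots\cup c_{n-1}$.

Divide the strands of the braid group $B_n$ into consecutive blocks of sizes $2$, $2$, $2h+1$ and $1$. The full twist on all $n$ strands is the product of the full twists on the blocks and of a positive braid $Q$, in which the four blocks make a full twist around each other as cables. These factors commute. We apply the homomorphism $B_n\to\Mod(\Sigma_g)$ which sends the standard generators to $t_1,\dots,t_{n-1}$. The chain relations give
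$$t_dt_e=t_1^2\,t_3^2\,\Theta\,Q,\qquad \Theta=(t_5\cdots t_{n-2})^{2h+1},\qquad \Theta^2=t_\delta,$$
where $Q\in\Pff$, and $t_1$, $t_3$, $\Theta$ and $Q$ commute pairwise. Consequently the mapping class $C=t_dt_et_1^{-1}t_3^{-1}$ satisfies
\begin{equation}\label{power}
C^{2l}=t_\delta^l\,t_1^{2l}\,t_3^{2l}\,Q^{2l}\in t_\delta^l\,\Pff\qquad\text{for all } l\geq0.
\end{equation}

The curves $d,e,c_1,c_3$ are pairwise disjoint. The curve $c_2$ meets each of $c_1$ and $c_3$ once and misses $d$ and $e$. The curve $c_n$ meets each of $d$ and $e$ once and misses $c_1$ and $c_3$. So both $d\cup c_1$ and $c_3\cup e$ have connected complement, and there is $f\in\Mod(\Sigma_g)$ with $f(d)=c_3$ and $f(c_1)=e$. Multiplying $f$ by a power of $t_\d$ does not change these equalities, so by (\ref{positive}) we may assume that $f\in\Pff$.

We now use the commutator argument of \cite{BV2,DKP}. Put $A=t_dt_1^{-1}$. Then $fAf^{-1}=t_3t_e^{-1}$, and so $A^mfA^{-m}=C^mf$ for all $m$. Since $A$ commutes with $C$, this can be rewritten as
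$$f=C^m\,(A^{-m}fA^m).$$
The second factor is a conjugate of $f$, hence lies in $\Pff$. Taking $m=2l$ and using (\ref{power}), we see that $t_\delta^{-l}f\in\Pff$ for every $l\geq0$.

By (\ref{positive}) there is an integer $k$ with $f^{-1}t_\d^{k-1}\in\Pff$. It depends only on $f$. Given $\psi\in\Mod(F)$, apply (\ref{positive}) in $S$ to find $l$ with $\psi^{-1}t_\delta^l\in\Pff(S)\subset\Pff$. Then
$$\psi^{-1}t_\d^k=(\psi^{-1}t_\delta^l)\,(t_\delta^{-l}f)\,(f^{-1}t_\d^{k-1})\,(t_1\cdots t_{2g})^{4g+2}.$$
All four factors lie in $\Pff$, and the curves $c_1,\dots,c_{2g}$ in the last one normally generate $\pi_1(\Sigma_g)$.
\end{proof}

\end{document}
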